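\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defini}[theorem]{Definition}
\newtheorem*{assumptions}{Assumptions}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\Uu}{\mathcal U}
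\newcommand{\lb}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}

\begin{document}

\title[Phase diagram on the Fibonacci and similar tree-strips]
{The phase diagram of random Schr\"odinger operators on the Fibonacci and similar tree-strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random Schr\"odinger operators on products of a finite graph with a tree of finite cone type, for potentials whose diagonal entries have a density. At every disorder the spectrum is purely absolutely continuous in an open set of energies and pure point in its complement. As the disorder tends to zero, the two phases are separated by the boundary of the $\ell^1$ spectrum of the free operator, up to finitely many energies. For the Fibonacci tree the limiting mobility edges are $\pm8/3$.
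\end{abstract}

\maketitle

\section{Introduction}

A matrix $S=(S_{pq})_{p,q=0}^L$ of non-negative integers generates rooted trees $\TT^{(0)},\dots,\TT^{(L)}$, called trees of finite cone type. Every vertex $x$ carries a label $l(x)$, the root of $\TT^{(p)}$ has label $p$, and a vertex of label $p$ gets $S_{pq}$ children of label $q$. Throughout, $S$ is irreducible and its largest row sum $Q$ is at least $2$. The main examples are the matrices $S^{K,L}$ of Sadel \cite{Sa2}, whose non-zero entries are
\[
S_{00}=K,\qquad S_{01}=S_{12}=\dots=S_{L-1,L}=S_{L0}=1 .
\]
The choice $K=L=1$ gives the Fibonacci trees.

Let $\TT$ be the disjoint union of the $\TT^{(p)}$. We write $|x|$ for the distance of $x$ to its root, $x_-$ for its parent and $\Nn(x)$ for the set of its children. The cone $\TT_x$ consists of $x$ and its descendants, and $w\ge x$ means $w\in\TT_x$. A vertex is \emph{branching} if it has at least two children. By irreducibility, any $L+1$ consecutive vertices of a descending path include a branching one. We number the labels so that some vertex of label $0$ has a sibling, as is the case for $S^{K,L}$. The root of $\TT^{(0)}$ is called $o$.

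With $\Delta$ the adjacency operator of $\TT$, consider on $\ell^2(\TT,\CC^m)$
\begin{equation}
(H_\lb\psi)(x)=(\Delta\psi)(x)+A\psi(x)+\lb V(x)\psi(x),\qquad \lb\ge0 .
\end{equation}
The matrix $A$ lies in the space $\Sym(m)$ of real symmetric $m\times m$ matrices and has eigenvalues $a_1,\dots,a_m$. The $V(x)\in\Sym(m)$ are independent and identically distributed (i.i.d.). When $A$ is the adjacency matrix of a finite graph and $V(x)$ is diagonal with i.i.d.\ entries, this is the Anderson model on the product graph.

Klein \cite{Kl} proved that weak disorder preserves purely absolutely continuous (a.c.) spectrum inside the free band of a regular tree. This was extended to the Bethe strip \cite{FHH,KS}, to classes of non-regular trees \cite{H,KLW}, and to tree-strips over them \cite{Sa1,Sa2}. Our starting point is the main theorem of \cite{Sa2}. For $S=S^{K,L}$ and bounded $V$, it gives purely a.c.\ spectrum for $(\lb,E)$ in some neighborhood of $\{0\}\times I_A^{K,L}$. Here $I_A^{K,L}=\bigcap_j(I^{K,L}+a_j)$, and $I^{K,L}$ is the a.c.\ spectrum of $\Delta$ with finitely many points removed.

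More is known on regular trees. Aizenman and Warzel \cite{AW} showed that at weak disorder resonances create a.c.\ spectrum up to the edges of the $\ell^1$ spectrum of $\Delta$. Beyond these edges the spectrum is pure point \cite{A}. Drogin and Smart \cite{DS} obtained purity of the a.c.\ spectrum in this whole range, and Aggarwal and Lopatto \cite{AL} located mobility edges for large degree. Shamis \cite{Sh} carried the resonance method over to the Bethe strip with GOE potential and asked about diagonal disorder. Sadel \cite{Sa2} asked whether the $\ell^1$ spectrum also determines the mobility edge on non-regular trees and tree-strips, such as the Fibonacci tree.

We answer this question positively, and we describe the spectral types at every disorder. On a non-regular tree the Green's function decays at different rates along different paths, and the part of the tree behind a vertex depends on its entire ancestry. We therefore use neither a Lyapunov exponent nor any symmetry of the tree. The resonance mechanism of \cite{AW} enters through an estimate that is uniform in the boundary conditions on both sides of a vertex.

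To state the results, let $\gamma_p(z)$, $\im z>0$, be the diagonal entry of $(\Delta-z)^{-1}$ at the root of $\TT^{(p)}$. Let $\Ee$ be the set of $E\in\RR$ for which some $\gamma_p(z)$ fails to have a finite non-zero limit $\gamma_p(E)$ as $z\to E$. For $E\notin\Ee$ let $R_s(E)$ be the spectral radius of $(S_{pq}|\gamma_q(E)|^s)_{p,q}$. By $\sigma_1(\cdot)$ we denote the set of real points in the spectrum of an operator on $\ell^1$. Thus $\sigma_1(H_0)=\bigcup_j(\sigma_1(\Delta)+a_j)$.

\begin{prop}\label{prop-free}
\begin{enumerate}[{\rm (i)}]
\item The sets $\Ee$ and $\{E:R_1(E)=1\}$ are finite.
\item An energy $E\notin\Ee$ lies in $\sigma_1(\Delta)$ if and only if $R_1(E)\ge1$. If $\im\gamma_p(E)>0$ for some $p$, then $R_1(E)>1$.
\item For the Fibonacci trees, $\Ee=\{0\}$, $R_1(E)=1$ only at $E=\pm\frac83$, and
\[
\sigma(\Delta)=\big[-\tfrac32\sqrt3,\tfrac32\sqrt3\big],\qquad \sigma_1(\Delta)=\big[-\tfrac83,\tfrac83\big].
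\]
\end{enumerate}
\end{prop}

\begin{assumptions} The following are in force throughout.
\begin{enumerate}
\item[{\rm (V)}] $V(x)=D(x)+W(x)$ with $D(x)=\diag(v_1(x),\dots,v_m(x))$, and all $v_j(x)$ and $W(x)$ are independent. The $W(x)\in\Sym(m)$ have an arbitrary common law with $\E\|W\|^2<\infty$. The $v_j(x)$ have a common density $\rho(v)\le C/(1+v^2)$. It vanishes outside an open interval $J\subset\RR$, bounded or not, and is bounded away from zero on compact subsets of $J$.
\item[{\rm (A)}] For every $\lb>0$, the only coordinate subspaces of $\CC^m$ that are almost surely invariant under $A+\lb W$ are $\{0\}$ and $\CC^m$.
\end{enumerate}
\end{assumptions}

This covers GOE potentials, and the Anderson model over any connected finite graph with uniform, Gaussian or Cauchy potential. At a value of $\lb$ where (A) fails, $H_\lb$ is a direct sum of operators of smaller width.

By Kolmogorov's zero-one law, $\sigma_\ess(H_\lb)$ is almost surely a non-random set $\Sigma_\lb$. Placing finitely supported approximate eigenvectors in infinitely many disjoint cones gives, as usual,
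\begin{equation}\label{eq-Sigma}
\Sigma_\lb\supset\sigma_\ess(\Delta)+\sigma(A+\lb W_0)+\lb\overline J
\end{equation}
for every $W_0$ in the support of the law of $W$. In particular $\Sigma_\lb=\RR$ if $J=\RR$ and $\lb>0$. Let $\mu_x$ be the $m\times m$ matrix-valued spectral measure of $H_\lb$ at $x$.

\begin{theorem}\label{th-main}
There is an open set $U\subset(0,\infty)\times\RR$ such that, for every $\lb>0$ and $U_\lb=\{E:(\lb,E)\in U\}$, the following hold almost surely.
\begin{enumerate}[{\rm (i)}]
\item The spectrum of $H_\lb$ in $U_\lb$ is purely absolutely continuous. For every $x$, the density of $\mu_x$ is positive definite almost everywhere in $U_\lb$.
\item The spectrum of $H_\lb$ in $\RR\setminus U_\lb$ is pure point. In particular there is no singular continuous spectrum.
\item Every eigenfunction with eigenvalue in $\Sigma_\lb$ belongs to $\ell^r$ for all $r>1$.
\end{enumerate}
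\end{theorem}

The next theorem locates $U$ at weak disorder. It involves the finite set $F=\sigma(A)+(\Ee\cup\{R_1=1\})$.

\begin{theorem}\label{th-weak}
\begin{enumerate}[{\rm (i)}]
\item Let $I\subset\sigma_1(H_0)\setminus F$ be compact. For all small $\lb>0$, the set $U_\lb$ contains all but finitely many points of $I\cap\Sigma_\lb$, and the spectrum in $I\cap\Sigma_\lb$ is almost surely purely absolutely continuous. If $J=\RR$, then $I\subset U_\lb$.
\item Let $I\subset\RR\setminus\sigma_1(H_0)$ be closed in $\RR$. Then $I\cap U_\lb=\emptyset$ for all small $\lb>0$.
\item For the Fibonacci trees, let $W$ be bounded and $\rho(v)\le C(1+|v|)^{-3}$. Then {\rm (i)} holds for every compact
\[
I\subset\bigcup_{j=1}^m\big(a_j-\tfrac83,\;a_j+\tfrac83\big).
\]
If $W=0$ and $J$ is bounded, then for all small $\lb>0$ the entire spectrum of $H_\lb$ is almost surely purely absolutely continuous.
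\end{enumerate}
\end{theorem}

\begin{remark}
By Theorem~\ref{th-main}\,{\rm(ii)} there is no a.c.\ spectral mass outside $U$. At weak disorder the intersection $I_A^{K,L}$ of the shifted bands, which may be empty, is replaced by the union of the larger shifted $\ell^1$ spectra. Theorem~\ref{th-weak}\,{\rm(iii)} also covers the energies $a_j$ excluded in \cite{Sa2}.

Two features of \cite{Sa2} are not recovered. That paper allows singular distributions, and it proves continuity of the averaged density. For general $S$ we also leave open the weak disorder behavior near $F$, and we do not bound the number of components of $U_\lb$.
\end{remark}

Let $H_x$ be the restriction of $H_\lb$ to $\TT_x$. The forward Green's matrix $\Gamma_x(z)=\Gamma_x(\lb,z)$ is the $(x,x)$ block of $(H_x-z)^{-1}$. For $u\in\CC^m$, the function $\delta_xu$ equals $u$ at $x$ and vanishes elsewhere. Theorem~\ref{th-main} rests on the following alternative.

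\begin{theorem}\label{th-green}
There are an open set $U\subset(0,\infty)\times\RR$ and sets $\Sigma_\lb^\circ\subset\Sigma_\lb$, with $\Sigma_\lb\setminus\Sigma^\circ_\lb$ locally finite, such that for every $\lb>0$:
\begin{enumerate}[{\rm (a)}]
\item For almost every $E\in U_\lb$, almost surely all $\Gamma_x(E+i0)$ exist and have positive definite imaginary part.
\item For every $E\in\Sigma^\circ_\lb\setminus U_\lb$, almost surely $(H_x-E)\psi=\delta_xu$ has a solution in $\bigcap_{r>1}\ell^r$ for all $x$ and $u$.
\end{enumerate}
\end{theorem}

The passage to spectral types is by spectral averaging, as in \cite{SW,AW,JL}.

\begin{proof}[Proof of Theorem~\ref{th-main}]
(i) The Stieltjes transform of $\mu_x$ is
\[
G_x(z)=(A+\lb V(x)-z-\Theta_x(z))^{-1},
\]
where $\Theta_x$ is the sum of the Green's matrices at the neighbors of $x$ after deleting $x$. This Herglotz function does not depend on $V(x)$, and $\im\Theta_x\ge\im\Gamma_y$ for $y\in\Nn(x)$. By (a) and Fubini's theorem there is almost surely a null set $Z$, not depending on $V(x)$, such that on $U_\lb\setminus Z$ the limit $\Theta_x(E+i0)$ exists and has positive definite imaginary part. The same then holds for $G_x$. So the singular part of $\mu_x$ in $U_\lb$ is carried by $Z$, and $\mu_x(Z)=0$ almost surely by Lemma~\ref{lem-av}\,(i).

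(ii) Call $E$ \emph{tame} for $w$ if it is not an eigenvalue of $H_w$ and $(H_w-E)\psi=\delta_wu$ is solvable in $\bigcap_{r>1}\ell^r$ for all $u$. In that case $(H_w-E-i\eta)^{-1}\delta_wu\to\psi$ in $\ell^2$ as $\eta\downarrow0$. This shows that tameness is a jointly measurable condition, and that $\Gamma_w(E+i0)$ exists and is real.

Let $Z_n$ be the set of $E\in\Sigma_\lb\setminus U_\lb$ that fail to be tame for some $w$ with $|w|=n$. A fixed energy is almost surely not an eigenvalue of $H_w$. Hence $Z_n$ is almost surely a null set, by (b). Lemma~\ref{lem-av}\,(i) gives $\mu_x(Z_n)=0$ almost surely for $|x|<n$.

For $E\in\Sigma_\lb\setminus(U_\lb\cup Z_n)$, the Schur complement of $H_\lb-E-i\eta$ on $\{|x|<n\}$ has a real limit as $\eta\downarrow0$. If the limit is invertible, then $\im G_x(E+i0)=0$, and the set of such $E$ is not charged by $\mu_x$. Otherwise a null vector extends into the cones of generation $n$ to an eigenfunction of $H_\lb$. There are only countably many eigenvalues, and outside $\Sigma_\lb$ the spectrum is discrete. This proves (ii).

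(iii) Let $H_\lb\psi=E\psi$ with $E\in\Sigma_\lb$ and $\psi(x)\ne0$. Then $\mu_x(\{E\})\neq0$, so $E\notin U_\lb\cup Z_n$ for $n>|x|$. On each cone $\TT_w$ with $|w|=n$, the function $\psi$ is the unique $\ell^2$ solution of $(H_w-E)\psi=-\delta_w\psi(w_-)$. Hence it lies in every $\ell^r$, $r>1$.
\end{proof}

Section~\ref{sec-free} treats the free operator. In Section~\ref{sec-rec} we define $U$ through limits of the recursion for $\Gamma_x$. Section~\ref{sec-res} shows that real limits satisfy an $\ell^1$ bound on each generation, and Section~\ref{sec-sum} turns this into $\ell^r$ summability over the tree. Theorems~\ref{th-green} and \ref{th-weak} are proved in Section~\ref{sec-concl}. Appendix~\ref{app} collects the averaging estimates.

\section{The free Green's functions}\label{sec-free}

The functions $\gamma_p$ satisfy
\begin{equation}\label{eq-free}
\gamma_p(z)\Big(z+\sum_qS_{pq}\gamma_q(z)\Big)=-1 .
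\end{equation}
For large $|z|$ the Jacobian of this polynomial system is $z\one+O(1/z)$, hence invertible. So the $\gamma_p$ are non-zero algebraic functions, and $\Ee$ is finite.

Fix $e\in\RR\setminus\Ee$ and write $\gamma_x=\gamma_{l(x)}(e)$. From \eqref{eq-free},
\begin{equation}\label{eq-imfree}
\im\gamma_p(z)=|\gamma_p(z)|^2\Big(\im z+\sum_qS_{pq}\im\gamma_q(z)\Big).
\end{equation}
Thus $\diag(|\gamma_p(z)|^2)S$ has spectral radius at most one, and in the limit $R_2(e)\le1$. A Perron vector gives $h_x=h_{l(x)}>0$ with $\sum_{y\in\Nn(x)}|\gamma_y|^2h_y\le h_x$. So $|\gamma_y|^2h_y/h_x\le1$, with strict inequality if $x$ is branching. Consequently there is $\nu=\nu(e)<1$ such that
\begin{equation}\label{eq-decay}
|\gamma_{x_1}\cdots\gamma_{x_n}|\le C\nu^n\quad\text{along every descending path.}
\end{equation}
Define $(\Uu g)(x)=\sum_{y\in\Nn(x)}\gamma_yg(y)$ and $(\Dd\psi)(x)=\gamma_x\psi(x_-)$, with $\Dd\psi=0$ at the roots. Then \eqref{eq-free} gives the factorization
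\begin{equation}\label{eq-fact}
\Delta-e=(1+\Uu)\,\gamma^{-1}(1+\Dd).
\end{equation}

Let $0<s\le1$ and let $t=(t_{pq})$ be positive weights, defined for $S_{pq}>0$. Let $\varpi(x)$ be the product of the weights $t_{l(w_-)l(w)}$ over the edges from the root to $x$. For a possibly random function $\psi$ put
\[
[\psi]=\sum_x\varpi(x)\,\E|\psi(x)|^s .
\]
This expression is subadditive in $\psi$. Let $R_{s,t}(e)$ be the spectral radius of the matrix $(S_{pq}t_{pq}|\gamma_q(e)|^s)$.

\begin{lemma}\label{lem-free}
Suppose that $\min t_{pq}>\nu(e)^s$ and $R_{s,t}(e)\ne1$. Then $[\psi]\le C\,[(\Delta-e)\psi]$ whenever $[\psi]<\infty$, with $C$ locally uniform in $(s,t)$. If $R_{s,t}(e)>1$, the roots may be omitted from the sum on the right.
\end{lemma}

\begin{proof}
Let $g=\gamma^{-1}(1+\Dd)\psi$ and $f=(1+\Uu)g$. By \eqref{eq-decay}, $[\Uu^n\phi]\le C(\nu^s/\min t_{pq})^n[\phi]$ for every $\phi$. Hence $g=\sum_n(-\Uu)^nf$ and $[g]\le C[f]$. Since $\Uu f$ does not involve the values of $f$ at the roots, the roots may be omitted on both sides.

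Now multiply $\varpi(x)$ by $h_{l(x)}$, where $h$ is the Perron vector belonging to $R_{s,t}$. This changes $[\,\cdot\,]$ by bounded factors and makes $[\Dd\psi]=R_{s,t}[\psi]$. Therefore $[(1+\Dd)\psi]\ge|R_{s,t}-1|\,[\psi]$. If $R_{s,t}>1$, this remains true without the roots on the left, because $\Dd\psi$ vanishes there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-free}]
(ii) Take $s=1$ and $t_{pq}=1$ in the last proof. Then $1+\Uu$ is invertible on $\ell^1$, and $\Dd/R_1$ is a non-surjective isometry for an equivalent norm. The spectrum of such an isometry is the closed unit disc. By \eqref{eq-fact}, $\Delta-e$ is invertible exactly when $R_1(e)<1$. If some $\im\gamma_p(e)>0$, then \eqref{eq-imfree} exhibits the eigenvalue one, as in \cite[Appendix~A]{Sa2}, so $R_2(e)=1$. Since $R_2\le\nu R_1$ by \eqref{eq-decay}, we get $R_1(e)>1$.

(i) If $R_1(e)=1$, all $\gamma_q(e)$ are real. So $e$ is a boundary zero of one of the finitely many functions $\det(\one-S\diag(\pm\gamma_q(z)))$. These are algebraic and tend to one at infinity, so they have finitely many zeros.

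(iii) Here \eqref{eq-free} reads $\gamma_1=-1/(z+\gamma_0)$ and $\gamma_0(\gamma_0+z)^2=-z$, which shows $\Ee=\{0\}$. By \cite[Proposition~1.1]{Sa2}, $\im\gamma_0(E)>0$ for $0<|E|<\frac32\sqrt3$. For $|E|>\frac32\sqrt3$ the cubic has three simple real roots, so the $\gamma_p$ are real analytic there. The identity $G_x=\gamma_x+\gamma_x^2G_{x_-}$ for the diagonal of $(\Delta-z)^{-1}$ then determines $\sigma(\Delta)$.

The function $R_1$ is even. At $\frac32\sqrt3$ we have $R_2=1$ by continuity, so $R_1>1$. From there on the functions $g_p=-\gamma_p>0$, and with them $R_1$, decrease strictly to zero. Finally, $R_1=1$ means $1/g_0=1+g_1$, while \eqref{eq-free} says $E=g_0+1/g_1=g_0+g_1+1/g_0$. The solution is $g_1=\frac12$, $g_0=\frac23$, $E=\frac83$.
\end{proof}

\section{Limits of the matrix recursion}\label{sec-rec}

The forward Green's matrices are complex symmetric and obey
\begin{align}
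\Gamma_x^{-1}&=A+\lb V(x)-z-\sum_{y\in\Nn(x)}\Gamma_y,\label{eq-rec}\\
\im\Gamma_x&=\Gamma_x^*\Big(\im z+\sum_{y\in\Nn(x)}\im\Gamma_y\Big)\Gamma_x .\label{eq-im}
\end{align}

\begin{defini}
A random family $(\zeta_x)_{x\in\TT}$, defined jointly with $(D,W)$, is \emph{self-similar} if it has the following two properties.
\begin{enumerate}[{\rm (a)}]
\item The law of $(D(w),W(w),\zeta_w)_{w\in\TT_x}$ depends only on $l(x)$.
\item For disjoint cones, these collections and the restriction of $(D,W)$ to the complement of the cones are mutually independent.
\end{enumerate}
A \emph{boundary field} at $(\lb,E)\in(0,\infty)\times\RR$ is a limit in law of $(\Gamma_x(\lb_k,z_k))_x$, jointly with $(D,W)$, where $\lb_k\to\lb$, $z_k\to E$ and $\im z_k>0$. It is \emph{real} if all its matrices are almost surely real. We define $U$ as the set of $(\lb,E)$ at which no boundary field is real.
\end{defini}

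Self-similarity is preserved under limits in law. By Lemma~\ref{lem-av}\,(ii), $\E\|\Gamma_x(\lb,z)\|^{1/2}\le C\lb^{-1/2}$. So every sequence $(\lb_k,z_k)$ as above has a subsequence defining a boundary field. Such a field satisfies \eqref{eq-rec} and \eqref{eq-im} with $z=E$, and in particular its matrices are invertible. It also follows that $(\lb,E)\in U$ if and only if
\[
\liminf_{(\lb',z)\to(\lb,E)}\ \sum_{|x|=0}\E\min\big(1,\|\im\Gamma_x(\lb',z)\|\big)>0 .
\]
Hence $U$ is open.

Fix a boundary field. For a descending path $x=x_0,\dots,x_n=w$ put
\[
P_{x,w}=\Gamma_{x_0}\Gamma_{x_1}\cdots\Gamma_{x_n}.
\]
By \eqref{eq-rec}, the function
\begin{equation}\label{eq-psi}
\psi(w)=(-1)^{|w|-|x|}P_{x,w}^\top u\qquad\text{solves}\qquad (H_x-E)\psi=\delta_xu
\end{equation}
pointwise on $\TT_x$. All finite matrices inverted below are almost surely invertible, because their determinants are non-zero polynomials in the $v_j(x)$.

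Our first lemma is a matrix version of the zero-one law \cite[Lemma~4.1]{AW}.

\begin{lemma}\label{lem-01}
Let $(\Gamma_x,N_x)$ be self-similar, where $N_x\subset\CC^m$ are subspaces with $\Gamma_xN_x\subset N_y$ for all $y\in\Nn(x)$. Then either all $N_x$ are almost surely $\{0\}$, or all are almost surely $\CC^m$.
\end{lemma}

\begin{proof}
The number $\E\dim N_x$ depends only on $l(x)$ and does not decrease from parent to child. By irreducibility it is constant. Hence $\Gamma_xN_x=N_y$ almost surely. The subspaces of two siblings are thus equal and independent, and so they are non-random.

Suppose that $N_x$ is non-random and $y\in\Nn(x)$. Write $\Gamma_x^{-1}=\lb D(x)+B_x$. The pair $(B_x,N_y)$ is independent of $D(x)$. The inclusion $(D+B_x)N_y\subset N_x$ therefore holds for a set of diagonal matrices $D$ of positive measure. Being an algebraic condition, it holds for all diagonal $D$. Hence $DN_y\subset N_x$ for all of them. As the dimensions agree, $N_y=N_x$, and this is a coordinate subspace.

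Every label occurs in every cone, so all $N_x$ equal one coordinate subspace $N$. It is invariant under all $\Gamma_x^{\pm1}$, hence under $A+\lb W(x)$ by \eqref{eq-rec}. Now use (A).
\end{proof}

The next lemma allows a side branch to act as a potential with a density on all of $\Sym(m)$.

\begin{lemma}\label{lem-ac}
In a real boundary field, the law of each $\Gamma_x$ is absolutely continuous on $\Sym(m)$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_m$ be the standard basis. By \eqref{eq-rec},
\begin{equation}\label{eq-der}
\partial\Gamma_x/\partial v_j(w)=-\lb\,(P_{x,w}e_j)(P_{x,w}e_j)^\top,\qquad w\ge x .
\end{equation}
Let $N_x\subset\Sym(m)$ be the orthogonal complement of all these matrices. It consists of those $q$ for which every $P_{x,w}^\top qP_{x,w}$ has zero diagonal. We claim that $N_x=\{0\}$.

Clearly $\Gamma_xN_x\Gamma_x\subset N_y$ for $y\in\Nn(x)$. As in the last proof, equality holds and the spaces of siblings are non-random. Moreover, if $N_x$ is non-random, then
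\[
(D+B_x)\,q\,(D+B_x)\in N_x\quad\text{for all }q\in N_y\text{ and all }D=\diag(d_1,\dots,d_m).
\]
Every coefficient of this polynomial in the $d_j$ lies in $N_x$. Put $e_{jk}=e_je_k^\top+e_ke_j^\top$. The quadratic coefficients give $q_{jk}e_{jk}\in N_x$. So all $N_x$ equal one space $N$, which is spanned by some of the $e_{jk}$. Since $N=\Gamma_xN_x\Gamma_x$, its elements have zero diagonal.

For $q=e_{jk}\in N$ the coefficient of $d_j$ is $\sum_i(B_x)_{ki}e_{ji}$. Thus the coordinate subspace spanned by $\{e_k:e_{jk}\in N\}$ is invariant under every $B_x$, and hence under every $\Gamma_x$. It does not contain $e_j$, so it is zero by Lemma~\ref{lem-01}. This proves the claim.

Regard $\Gamma_x$ as a function of the $v_j(w)$ in the first $n$ generations of $\TT_x$, with the $W(w)$ and the Green's matrices of the next generation frozen. By the claim, almost surely this map is a submersion at the realized point for some $n$. The preimage of a null set under a submersion is a null set, and the lemma follows from Fubini's theorem.
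\end{proof}

A real boundary field retains a trace of the imaginary parts that vanished in the limit. This is the linear stability of \cite{AAT}; rescaled imaginary parts are also used in \cite{AW,JLW}. We need a version for general norms.

\begin{lemma}\label{lem-norm}
Let $r\ge1$ and $\theta_k\to1$. Let $(\Gamma^k_x,\|\cdot\|_{x,k})$ be self-similar families of matrices and norms on $\CC^m$ such that
\[
\|u\|_{x,k}^r\ge\theta_k\sum_{y\in\Nn(x)}\|\Gamma_x^ku\|_{y,k}^r .
\]
Suppose that $\Gamma^k$ converges in law, jointly with $(D,W)$, to a boundary field $\Gamma$. Then $\Gamma$ can be realized within a self-similar family $(\Gamma_x,\|\cdot\|_x)$ with norms satisfying
\begin{equation}\label{eq-norm}
\|u\|_x^r\ge\sum_{y\in\Nn(x)}\|\Gamma_xu\|_y^r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Kk^k_x$ be the unit balls. For each $k$, multiply all norms by one constant so that the standard Gaussian measure of $\Kk^k_o$ has expectation $\frac12$. The non-empty closed convex balanced subsets of $\CC^m$ form a compact metrizable space under Kuratowski convergence. Gaussian measure is continuous on this space, since convex sets have null boundary. Passing to a subsequence and using Skorokhod's representation, we may assume that $(\Gamma^k_x,\Kk_x^k)\to(\Gamma_x,\Kk_x)$ almost surely, jointly with the potentials.

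In the limit $\Gamma_x\Kk_x\subset\Kk_y$ for $y\in\Nn(x)$. So Lemma~\ref{lem-01} applies both to the span of $\Kk_x$ and to the largest subspace contained in $\Kk_x$. The normalization excludes that $\Kk_o$ is almost surely $\{0\}$ or almost surely $\CC^m$. Hence each $\Kk_x$ spans $\CC^m$ and contains no line. It is therefore the unit ball of a norm $\|\cdot\|_x$. The norms converge locally uniformly, which gives \eqref{eq-norm}.
\end{proof}

Apply this to $\|u\|^2_{x,k}=u^*\im\Gamma_x(\lb_k,z_k)u$. By \eqref{eq-im}, \emph{every boundary field carries norms satisfying \eqref{eq-norm} with $r=2$.}

\section{Resonances}\label{sec-res}

We first define $\Sigma^\circ_\lb$. Fix $\eps_0>0$ such that $J_0=\{v:\dist(v,\RR\setminus J)\ge\eps_0\}$ is not empty. Take one realization of $H_\lb$ with essential spectrum $\Sigma_\lb$, with all $v_j(x)\in J$, and with all $W(x)$ in the support of their law. Move each $v_j(x)$ to the nearest point of $J_0$ and call the resulting operator $H'$. Put
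\[
\Sigma^\circ_\lb=\{E\in\Sigma_\lb:\dist(E,\sigma_\ess(H'))<\lb\eps_0\}.
\]
As $\|H'-H_\lb\|\le\lb\eps_0$, the remaining points of $\Sigma_\lb$ have distance exactly $\lb\eps_0$ from $\sigma_\ess(H')$. They form a locally finite set. If $J=\RR$, then $\Sigma_\lb^\circ=\RR$.

In this section and the next we fix $E\in\Sigma^\circ_\lb$ and a \emph{real} boundary field at $(\lb,E)$. Constants may depend on this field.

\begin{lemma}\label{lem-unbdd}
For every vertex $y$ and every $B\in\Sym(m)$, the random matrix $(B-\Gamma_y)^{-1}$ is not essentially bounded.
\end{lemma}

\begin{proof}
Suppose that it is bounded. After a small perturbation we may assume that $B$ is invertible. Then $(\Gamma_y^{-1}-B^{-1})^{-1}=B(B-\Gamma_y)^{-1}B-B$ is bounded as well.

Let $\Lambda$ consist of the first $n$ generations of $\TT_y$. Form the real symmetric matrix $\Mm$ by restricting $H_\lb-E$ to $\Lambda$, subtracting $B^{-1}$ at $y$, and subtracting $\sum_{w'\in\Nn(w)}\Gamma_{w'}$ at each $w$ in the last generation. The $(y,y)$ block of $\Mm^{-1}$ is $(\Gamma_y^{-1}-B^{-1})^{-1}$. By Fubini's theorem and continuity, for almost all values of the other variables, its bound holds for \emph{all} $v_j(w)\in J$, $w\in\Lambda$, at which $\Mm$ is invertible.

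Since $E\in\Sigma_\lb^\circ$, there are $\eps<\eps_0$ and a finitely supported unit vector $\phi$ with $\|(H'-E)\phi\|<\lb\eps$. We can take $\phi$ to live on one tree and to vanish at its root. For large $n$ we can copy it into $\Lambda$, away from $y$ and from the last generation. With positive probability, $\|\Mm\phi\|<\lb\eps$ and all $v_j(w)$, $w\in\Lambda$, have distance more than $\eps$ from $\RR\setminus J$. On this event $\Mm+\lb\tau$ has a null vector $\psi\ne0$ for some $|\tau|<\eps$. Adding $\lb\tau$ shifts all $v_j(w)$ inside $J$, so the bound on the $(y,y)$ block forces $\psi(y)=0$.

Let $w$ be a vertex of smallest generation with $\psi(w)\ne0$. The equation at $w_-$ shows that $\psi(\tilde w)\ne0$ for a sibling $\tilde w$. Hence $-\lb\tau$ is a common eigenvalue of the restrictions of $\Mm$ to $\TT_w$ and to $\TT_{\tilde w}$. These two matrices are independent, and a fixed number is almost surely not an eigenvalue of either. So the event has probability zero, a contradiction.
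\end{proof}

For a vertex $x$ which is not a root, define
\[
X_x=A+\lb V(x_-)-E-\sum_{y\in\Nn(x_-)\setminus\{x\}}\Gamma_y,\qquad\text{so that}\quad\Gamma_{x_-}^{-1}=X_x-\Gamma_x .
\]
Along a descending path these matrices are independent, and $X_x$ is independent of the cone $\TT_x$. If $x$ has a sibling, $X_x$ has an absolutely continuous law by Lemma~\ref{lem-ac}.

\begin{lemma}\label{lem-res}
For every $M$ there is $c_1\in(0,1)$ with the following property. If $x$ has a sibling, $B\in\Sym(m)$, $\|B\|\le M$, $b,u\in\RR^m$ are unit vectors and $t\ge1/c_1$, then
\[
\PP\Big(|b^\top(X_x-B)^{-1}u|>t,\ \ \|(X_x-B)^{-1}\|\le t/c_1\Big)\ge c_1/t .
\]
\end{lemma}

\begin{proof}
Let $D'$ be diagonal, with independent entries uniform on a compact subinterval of $J$. Let $\tau$ be independent and uniform on $[-\eps,\eps]$. For small $\eps$, the law of $D(x_-)$ dominates a positive multiple of the law of $D'+\tau\one$. So we may replace $X_x$ by $X'+\lb\tau$, where $X'$ is defined with $D'$ in place of $D(x_-)$.

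By compactness it suffices to treat $(B,b,u)$ near a given $(B_0,b_0,u_0)$. By Lemma~\ref{lem-unbdd}, $X'-B_0$ has an eigenvalue in $(-\lb\eps,\lb\eps)$ with positive probability. By Lemma~\ref{lem-ac}, almost surely its eigenvalues are simple and no eigenvector is orthogonal to $b_0$ or $u_0$. Hence there are $\kappa\in(0,1)$ and an event of probability at least $\kappa$ on which the following holds for all $(B,b,u)$ within distance $\kappa$ of $(B_0,b_0,u_0)$. The matrix $X'-B$ has a simple eigenvalue $e$ with $|e|<\lb\eps-\kappa$, at distance at least $2\kappa$ from the other eigenvalues, whose unit eigenvector $\phi$ satisfies $|b^\top\phi\,\phi^\top u|\geq\kappa$.

Let $t\ge1/\kappa$. The condition $\kappa/(4t)<|e+\lb\tau|<\kappa/(2t)$ has probability $\kappa/(4\lb\eps t)$. When it holds, the matrix element exceeds $2t-1/\kappa\ge t$ in modulus and the norm is at most $4t/\kappa$.
\end{proof}

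Let $x=x_0,\dots,x_n=w$ be a descending path with $n\ge1$. By the \emph{segment} $(x,w)$ we mean the block tridiagonal matrix with diagonal $X_{x_1},\dots,X_{x_n}$ and off-diagonal blocks $-\one$. It is independent of the cone $\TT_w$. Denote the upper left, upper right and lower right blocks of its inverse by $\alpha_{x,w}$, $\beta_{x,w}$ and $\omega_{x,w}$. The block $\beta_{x,w}$ is almost surely invertible, and Schur's formula gives
\begin{equation}\label{eq-schur}
P_{x,w}=\beta_{x,w}G,\quad \Gamma_x=\alpha_{x,w}+\beta_{x,w}G\beta_{x,w}^\top,\quad\text{where } G=(\Gamma_w^{-1}-\omega_{x,w})^{-1}.
\end{equation}

\begin{prop}\label{prop-l1}
For every $s\in(0,1)$,
\[
\sup_n\sum_{a\ge o,\ |a|=n}\big(\E\|P_{o,a}\|^s\big)^{1/s}<\infty .
\]
\end{prop}

The idea is that a resonance below $a$ transmits a rare, large norm to the root with probability of order $\|\beta_{o,a}\|$. Large norms are no more frequent at the root than elsewhere, so these probabilities must have a bounded sum.

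\begin{proof}
We use norms satisfying \eqref{eq-norm} with $r=2$. Call a segment \emph{bounded} if its blocks $\alpha,\beta,\omega$ have norm at most $M$. Condition on everything but the $v_j$ in its two end blocks. By Lemma~\ref{lem-av}\,(ii), it then fails to be bounded with probability at most $CM^{-1/2}$. By H\"older's inequality and Lemma~\ref{lem-av}\,(iii), we can fix $M\ge1$ so large that every segment satisfies
\begin{equation}\label{eq-trunc}
\E\|\beta\|^s\le2\,\E\big(\|\beta\|^s;\ \text{the segment is bounded}\big).
\end{equation}
We also take $M$ so large that each of the following has probability at least $\frac78$: a given segment is bounded; $\|X_x\|\le M$; $\|(X_x-B)^{-1}\|\le M$ for a given $B\in\Sym(m)$. Put $M_1=M+M^3$. Let $c_1$ be the constant of Lemma~\ref{lem-res} for the bound $2M_1+1$, and put $\eps=c_1/M^2$.

\emph{Step 1: weakly transmitting segments.} Every cone $\TT_y$ contains infinitely many vertices $x$ of label $0$ that have a sibling, satisfy $x_->y$, and have disjoint cones. For these, \eqref{eq-norm} gives $\sum_x\|P_{y,x_-}^\top u\|_x^2\le\|u\|_y^2$. The norms $\|\cdot\|_x$ are identically distributed, so $P_{y,x_-}\to0$ in probability. The matrices $\Gamma_{x_-}^{-1}-\omega_{y,x_-}$ are tight, so $\beta_{y,x_-}\to0$ in probability by \eqref{eq-schur}. We can therefore choose one such $x$, in a way depending only on $l(y)$, and a constant $c>0$ such that with probability at least $\frac12$
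\begin{equation}\label{eq-buffer}
(y,x_-)\text{ is bounded},\qquad\|\beta_{y,x_-}\|\le\eps,\qquad\|\beta_{y,x_-}^{-1}\|\le1/c .
\end{equation}

\emph{Step 2: gluing.} Let $|a|=n\ge1$. Choose a child $y$ of $a$, let $x=x(a)$ be given by Step 1, and put $w=x_-$. With $G'=(X_y-\omega_{o,a}-\alpha_{y,w})^{-1}$ we have
\begin{gather*}
\beta_{o,w}=\beta_{o,a}G'\beta_{y,w},\\
\alpha_{o,w}=\alpha_{o,a}+\beta_{o,a}G'\beta_{o,a}^\top,\qquad
\omega_{o,w}=\omega_{y,w}+\beta_{y,w}^\top G'\beta_{y,w}.
\end{gather*}
Let $\Omega_a$ be the event that $(o,a)$ is bounded. Given the segment $(o,a)$, the conditions \eqref{eq-buffer}, $\|X_y\|\le M$ and $\|G'\|\le M$ hold together with probability at least $\frac14$. On $\Omega_a$ they imply
\begin{equation}\label{eq-glue}
\|\alpha_{o,w}\|,\ \|\omega_{o,w}\|\le M_1,\qquad \frac{c}{3M}\|\beta_{o,a}\|\le\|\beta_{o,w}\|\le c_1 .
\end{equation}

\emph{Step 3: rare events.} For a vertex $x$ of label $0$, let $h_x=\max\{\|u\|_x:u\in\RR^m,|u|=1\}$ if $\|\Gamma_x\|\le M_1+1$, and $h_x=0$ otherwise. These variables have the same law as $h_o$, and $\PP(h_o>0)\ge\frac78$. For $0<q<\frac12$ choose $h_*>0$ with
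\[
\PP(h_o>h_*)\le q\le\PP(h_o\ge h_*).
\]
Choose events $F_x\subset\{h_x\ge h_*\}$ of probability $q$, determined by the cone $\TT_x$. On $F_x$, a supporting functional at the maximizer gives a unit vector $u_x\in\RR^m$ with $\|u\|_x\ge h_*|u_x^\top u|$ for all $u\in\RR^m$.

Now let $x=x(a)$ and $w=x_-$. Condition on the cone $\TT_x$ and on the segment $(o,w)$, and suppose that $F_x$ and \eqref{eq-glue} hold. The matrix $X_x$ is independent of these data. Apply Lemma~\ref{lem-res} with
\[
B=\Gamma_x+\omega_{o,w},\qquad u=u_x,\qquad t=1/\|\beta_{o,w}\|,
\]
and with $b$ a top right singular vector of $\beta_{o,w}$. By \eqref{eq-schur}, with conditional probability at least $c_1\|\beta_{o,w}\|$ we have
\[
|P_{o,w}u_x|>1\qquad\text{and}\qquad\|\Gamma_o\|\le M_1+\|\beta_{o,w}\|/c_1\le M_1+1 .
\]
Since $\|u\|_o\ge\|P_{o,w}^\top u\|_x\ge h_*|u^\top P_{o,w}u_x|$, this implies $h_o>h_*$.

Thus the events $F'_a=F_{x(a)}\cap\{h_o>h_*\}$ satisfy $\PP(F'_a)\ge c_2q\,\E(\|\beta_{o,a}\|;\Omega_a)$, with $c_2>0$ independent of $a$, $n$ and $q$. The cones of the $x(a)$ are disjoint, so two of these events intersect with probability at most $q^2$. By Bonferroni's inequality,
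\[
q\ge\PP(h_o>h_*)\ge c_2q\sum_{|a|=n}\E(\|\beta_{o,a}\|;\Omega_a)-Q^{2n}q^2 .
\]
Letting $q\to0$ at fixed $n$ shows that the sum is at most $1/c_2$.

Finally, average \eqref{eq-schur} over $D(a)$ and use \eqref{eq-trunc} and Jensen's inequality. This gives
$\E\|P_{o,a}\|^s\le C\,\E\|\beta_{o,a}\|^s\le2C\big(\E(\|\beta_{o,a}\|;\Omega_a)\big)^s$, which completes the proof.
\end{proof}

\section{Summability of real solutions}\label{sec-sum}

Proposition~\ref{prop-l1} gives no decay in $n$, and no exponential decay is to be expected on the boundary of $U$. The following argument does not need any.

\begin{prop}\label{prop-sum}
Almost surely, $\sum_{w\ge x}\|P_{x,w}\|^r<\infty$ for all $x$ and all $r>1$.
\end{prop}

\begin{proof}
We work on $\TT^{(0)}$ and write $P_x=P_{o,x_-}$ and $P_o=\one$. Then $P_{o,w}=P_xP_{x,w}$ with $P_x$ invertible. As all labels occur in $\TT^{(0)}$, almost sure summability passes from $o$ to every vertex. We may assume $1<r<2$.

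\emph{Step 1: summability with a random factor.} By Proposition~\ref{prop-l1} and H\"older's inequality,
\begin{equation}\label{eq-subexp}
\sum_{|w|=n}\E\|P_{o,w}\|^s\le C_s\,Q^{(1-s)n}.
\end{equation}
Given $\theta<1$, choose $s<1$ with $\theta^sQ^{1-s}<1$. Then $\sum_w\theta^{|w|}\|P_{o,w}\|$ has a finite moment of order $s$. Hence
\[
\|u\|_{x,\theta}=\sum_{w\ge x}\theta^{|w|-|x|}\,|P_{x,w}^\top u|
\]
defines norms, and $\|u\|_{x,\theta}\ge\theta\sum_{y\in\Nn(x)}\|\Gamma_xu\|_{y,\theta}$. Letting $\theta\uparrow1$ in Lemma~\ref{lem-norm}, we obtain norms $\|\cdot\|_x$ that satisfy \eqref{eq-norm} with exponent one.

Put $\vartheta(x)=\sum_j\|P_x^\top e_j\|_x$, so that $\vartheta(x)\ge\sum_{y\in\Nn(x)}\vartheta(y)$. The differences $\vartheta(x)^r-\sum_{y\in\Nn(x)}\vartheta(y)^r$ are non-negative and add up to at most $\vartheta(o)^r$. At a branching vertex the difference is at least $(2^r-2)\min_{y\in\Nn(x)}\vartheta(y)^r$. Therefore
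\begin{equation}\label{eq-xi}
\sum_{x\text{ branching}}\xi_x\|P_x\|^r<\infty,\qquad \xi_x=\min_{y\in\Nn(x)}\ \min_{|u|=1}\|\Gamma_xu\|_y^r>0 .
\end{equation}
The remaining steps remove the factor $\xi_x$.

\emph{Step 2: most branching vertices.} We use the device of Jeulin's lemma \cite{J}. Let $\Ff_n$ be generated by $D(w),W(w)$ for $|w|<n$ and by $\Gamma_w$ for $|w|=n$. This is a filtration. For $|x|=n$, the matrix $P_x$ is $\Ff_n$-measurable, and the law of the cone $\TT_x$ given $\Ff_n$ is its law given $\Gamma_x$.

Call $\zeta_x=(l(x),\Gamma_x)$ the state of $x$. A set $\Bb$ of states is \emph{$\kappa$-small} if $\PP(\zeta_x\in\Bb)\le\kappa$ for every branching $x$. Given $\kappa>0$, Markov's inequality provides $c>0$ and a $\frac\kappa2$-small set $\Bb_0$ such that $\PP(\xi_x<c\mid\Gamma_x)\le\frac14$ whenever $x$ is branching and $\zeta_x\notin\Bb_0$. Put $b_x=\|P_x\|^r$ for these $x$, and $b_x=0$ otherwise. For $\Omega_T=\{\sum_xb_x\xi_x\le T\}$ we get
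\[
T\ge\sum_x\E(b_x\xi_x;\Omega_T)\ge c\,\E\sum_xb_x\big(\PP(\Omega_T\mid\Ff_{|x|})-\tfrac14\big)_+ .
\]
By martingale convergence, $\sum_xb_x<\infty$ almost surely on $\{\PP(\Omega_T\mid\Ff_\infty)>\frac12\}$. By \eqref{eq-xi}, the probability of this event tends to one as $T\to\infty$. Hence
\begin{equation}\label{eq-b}
\sum_xb_x<\infty\qquad\text{almost surely.}
\end{equation}

\emph{Step 3: excursions through a small set.} Given a set $\Bb$ of states, call $x$ \emph{good} if it is branching and $\zeta_x\notin\Bb$. Let $\Cc_x$ be the set of $w\ge x$ for which there is no good $y$ with $x<y\le w$. Put $Y_x=\sum_{w\in\Cc_x}\|P_{x,w}\|^r$. We claim that there are $\kappa>0$ and $C$ such that
\begin{equation}\label{eq-Y}
\E\big(Y_x(1+\|\Gamma_x\|)^{-r}\big)\le C\qquad\text{for all $x$ and all $\kappa$-small }\Bb .
\end{equation}

First regard $\Gamma_x$ as a function of a single variable $v=v_j(w)$. By \eqref{eq-der},
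\[
\partial_v\arg\det(\Gamma_x+i)=\lb\,|(\Gamma_x+i)^{-1}P_{x,w}e_j|^2 .
\]
The matrix $\Gamma_x$ is a diagonal block of the inverse of a finite matrix in which $v$ occurs in one entry. So $\det(\Gamma_x+i)$ is a quotient of two affine functions of $v$, and the left side has integral at most $2\pi$. As $\rho$ is bounded,
\begin{equation}\label{eq-second}
\E\big(\|P_{x,w}\|^2(1+\|\Gamma_x\|)^{-2}\big)\le C\qquad\text{for all }w\ge x .
\end{equation}

Next let $y$ be branching, $y'\in\Nn(y)$, $y''\in\Nn(y')$ and $\eps>0$. By Lemma~\ref{lem-av}\,(ii) there is $M$ such that, given the cone $\TT_{y''}$, we have $\|X_{y'}\|,\|\Gamma_{y'}\|\le M$ with probability at least $1-\frac\eps2$. Let $f$ be the density of $\Gamma_y^{-1}=X_{y'}-\Gamma_{y'}$, and let
\[
Z=\{B\in\Sym(m):\ \|B\|\le2M,\ f(B)>0,\ (l(y),B^{-1})\in\Bb\}.
\]
Since $\int_Zf\le\kappa$, the Lebesgue measure of $Z$ tends to zero with $\kappa$, uniformly in $\Bb$. The matrix $X_{y'}$ has an absolutely continuous law and is independent of the cone $\TT_{y'}$. So for small $\kappa$, the event $\zeta_y\in\Bb$ has probability at most $\eps$ given the cone $\TT_{y''}$.

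If $|w|-|x|=n$, there are $\lfloor n/(L+2)\rfloor$ branching vertices $y$ with $x<y\le w$ at mutual distance at least two. Successive conditioning gives $\PP(w\in\Cc_x)\le\eps^{\lfloor n/(L+2)\rfloor}$. By \eqref{eq-second} and H\"older's inequality, the left side of \eqref{eq-Y} is at most
$C\sum_nQ^n\eps^{(1-r/2)\lfloor n/(L+2)\rfloor}$. This is finite for small $\eps$, which proves the claim.

\emph{Step 4: choice of the set.} Take $\kappa$ from Step 3 and $\Bb_0$ from Step 2. Write $\E(Y_x\mid\Gamma_x)=\Phi_\Bb(\zeta_x)$. By \eqref{eq-Y} and Markov's inequality there is $M'$ such that $\{\Phi_\Bb>M'\}$ is $\frac\kappa2$-small whenever $\Bb$ is $\kappa$-small. Define
\[
\Bb_{k+1}=\Bb_0\cup\{\Phi_{\Bb_k}>M'\},\qquad\Bb=\bigcup_k\Bb_k .
\]
The function $\Phi_\Bb$ increases with $\Bb$. So, up to null sets, the $\Bb_k$ increase, and they and $\Bb$ are $\kappa$-small. By monotone convergence $\Phi_\Bb\le M'$ outside $\Bb$. For this $\Bb$ we thus have $\E(Y_x\mid\Ff_{|x|})\le M'$ at every good $x$.

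Sorting the vertices $w$ by the last good vertex on the path from $o$ to $w$ gives
\[
\sum_w\|P_{o,w}\|^r\le Y_o+\sum_{x\text{ good}}b_xY_x .
\]
Here $Y_o<\infty$ by \eqref{eq-Y}. If the last sum is restricted to those $x$ with $\sum_{|y|\le|x|}b_y\le T$, its expectation is at most $M'T$. By \eqref{eq-b}, almost surely this is no restriction for large $T$.
\end{proof}

\section{Conclusions}\label{sec-concl}

\begin{proof}[Proof of Theorem~\ref{th-green}]
(a) For almost every $E$, the limits $\Gamma_x(E+i0)$ exist almost surely and form a boundary field. By \eqref{eq-im}, Lemma~\ref{lem-01} applies to $N_x=\ker\im\Gamma_x$. If $E\in U_\lb$, the field is not real, so $N_x=\{0\}$.

(b) For $E\notin U_\lb$ there is a real boundary field. Apply Proposition~\ref{prop-sum} to the solutions \eqref{eq-psi}. They lie in the domain of $H_x$, because they are in $\ell^2$ and $H_0$ is bounded.
\end{proof}

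\begin{proof}[Proof of Theorem~\ref{th-weak}\,{\rm(i)}]
Let $E_0\in I$ and write $E_j=E_0-a_j$ for $1\le j\le m$. We only use that no $E_j$ lies in $\Ee$ and that $R_1(E_j)>1$ for some $j$, say $j=1$. We show that no $(\lb,E)$ near $(0,E_0)$ has $E\in\Sigma^\circ_\lb\setminus U_\lb$. The assertion then follows by compactness, since a fixed finite set almost surely carries no spectral measure.

Choose $\theta<1$ close to one, and then $s<1$ close to one, so that for all $j$
\[
\theta>\nu(E_j)^s,\qquad\theta R_s(E_j)\ne1,\qquad\theta R_s(E_1)>1,\qquad\theta Q^{1-s}<1 .
\]
Use the weights $t_{pq}=\theta$. Suppose that $E\in\Sigma^\circ_\lb\setminus U_\lb$ and take a real boundary field. Let $\psi$ be the solution \eqref{eq-psi} with $x=o$ and with $u$ a unit eigenvector of $A$ for $a_1$. Then $0<[\psi]<\infty$ by \eqref{eq-subexp}, and
\begin{equation}\label{eq-pert}
(\Delta+A-E_0)\psi=\delta_ou+(E-E_0-\lb V)\psi .
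\end{equation}
By \eqref{eq-schur}, $\psi(w)=(\lb V(w)-B)^{-1}b$ with $B$ and $b$ independent of $V(w)$. Lemma~\ref{lem-av}\,(iv) therefore gives $[V\psi]\le C[\psi]$.

Now apply Lemma~\ref{lem-free} to each component of \eqref{eq-pert} in an eigenbasis of $A$. The source $\delta_ou$ occurs only in the first component, where the root may be omitted. Hence
\[
[\psi]\le C\big(|E-E_0|^s+\lb^s\big)[\psi],
\]
with $C$ independent of $\lb$, $E$ and the field. This is impossible for $(\lb,E)$ near $(0,E_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-weak}\,{\rm(ii)}]
We follow Aizenman \cite{A}. The $\ell^1$ operator norm of $(H_0-z)^{-1}$ is bounded for $z=E+i\eta$ with $E\in I$ and small $\eta>0$. Let $d$ be the graph distance. Conjugation by $e^{\kappa\min(d(x,\cdot),n)}$ changes $H_0$ by $O(\kappa)$ in this norm, uniformly in $x$ and $n$. So for small $\kappa>0$ the blocks $G_0(y,x)$ of $(H_0-z)^{-1}$ satisfy $\sum_ye^{\kappa d(x,y)}\|G_0(y,x)\|\le C$. By H\"older's inequality, for $s<1$ close to one the symmetric kernel $k(x,y)=\|G_0(x,y)\|^s$ has uniformly bounded row sums.

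Let $\psi=(H_\lb-z)^{-1}\delta_ou$ with $|u|=1$, and let $g(x)=\E|\psi(x)|^s\le\eta^{-s}$. The resolvent identity and Lemma~\ref{lem-av}\,(iv) give
\[
g(x)\le k(x,o)+C\lb^s\sum_yk(x,y)g(y).
\]
For small $\lb$, iteration yields $\E\|\psi\|_{\ell^2}^s\le\sum_xg(x)\le C$, uniformly in $z$. Hence $u^*\im\Gamma_o(z)u=\eta\|\psi\|^2_{\ell^2}\to0$ in probability as $\eta\downarrow0$. The same applies at the other roots, so there is a real boundary field at $(\lb,E)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-weak}\,{\rm(iii)}]
By Proposition~\ref{prop-free}\,(iii), the proof of (i) applies to every $E_0\in I\setminus\sigma(A)$. Let $E_0\in\sigma(A)$. The free equation at energy zero has bounded solutions carried by a single ray, so Lemma~\ref{lem-free} is not available for all components. The missing growth will come from the disorder.

Suppose that $E\in\Sigma^\circ_\lb\setminus U_\lb$ along a sequence $(\lb,E)\to(0,E_0)$; the symbol $o(\cdot)$ refers to this limit. Fix $\theta\in(\frac34,1)$ such that $\theta>\nu(E_j)$ and $\theta|\gamma_0(E_j)|+|\gamma_0(E_j)\gamma_1(E_j)|\ne1$ whenever $E_j=E_0-a_j\ne0$. Put
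\[
\tau=\lb^{3/2},\qquad s=1-(\log\lb)^{-2},\qquad t_{00}=\theta,\quad t_{01}=1,\quad t_{10}=1-\tau .
\]
For small $\lb$, Lemma~\ref{lem-free} applies at all $E_j\ne0$ with a uniform constant. We have $\lb\le\lb^s\le2\lb$, and the constant $\Lambda_s$ of Lemma~\ref{lem-av}\,(v) is at most a power of $|\log\lb|$.

Let $\Pi$ project orthogonally onto $\ker(A-E_0)$. Define $\psi$ as in (i), with a unit vector $u=\Pi u$. Since $\theta^{1/(1-s)}<\tau$, we have $\theta^{1/(1-s)}+(1-\tau)^{1/(1-s)}<1$. So $\sum_{|w|=n}\varpi(w)^{1/(1-s)}$ decays exponentially in $n$. Proposition~\ref{prop-l1} and H\"older's inequality give $[\psi]<\infty$.

Write $\xi=\Pi\psi$ and $\phi=\psi-\xi$. By \eqref{eq-pert} and Lemmas~\ref{lem-free} and \ref{lem-av}\,(v),
\[
[\phi]\le C|E-E_0|^s[\phi]+C\lb\Lambda_s([\xi]+[\phi]),\qquad\text{hence}\quad[\phi]\le C\lb\Lambda_s[\xi].
\]
Put $Z=\Pi(E-E_0-\lb V)$ and $f=-\lb\Pi V\phi$. Then
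\[
\Delta\xi=\delta_ou+Z\xi+f,\qquad[f]\le C\lb^2\Lambda_s^2[\xi]\le\tau[\xi],
\]
and $\E|Z\xi(w)|^s\le o(1)\,\E|\xi(w)|^s$ uniformly in $w$.

For $x$ of label $0$, let $\hat x$ and $x'$ be its children of labels $0$ and $1$, and let $x''$ be the child of $x'$. With the convention $\xi(o_-)=-u$, the equations are
\begin{align}
\xi(x_-)+\xi(\hat x)+\xi(x')&=Z\xi(x)+f(x),\label{eq-0}\\
\xi(x)+\xi(x'')&=Z\xi(x')+f(x').\label{eq-1}
\end{align}
Let $\sfa$ and $\sfb$ be the contributions of labels $0$ and $1$ to $[\xi]$. Let $\sfa_1$ and $\sfa_2$ be the contributions of the vertices of the form $\hat x$ and $x''$, so that $\sfa_1+\sfa_2\le\sfa$. In each estimate below we solve one equation for one term, take $\E|\cdot|^s$, multiply by $\varpi(x)$ and sum over $x$.

Solving \eqref{eq-1} for $Z\xi(x')$ and using the second bound of Lemma~\ref{lem-av}\,(v) gives
$\lb\Lambda_s^{-1}\sfb\le3\sfa+\tau(\sfa+\sfb)$. Hence $\tau\sfb\le o(1)\sfa$ and $[f]\le o(1)\sfa$. Solving \eqref{eq-0} for $\xi(x_-)$ gives
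\[
1+\theta\sfa+(1-\tau)\sfb\le\sfa_1/\theta+\sfb+o(1)\sfa ,
\]
and therefore
\begin{equation}\label{eq-flow}
1+\theta\sfa\le\sfa_1/\theta+o(1)\sfa .
\end{equation}
Now sum only over those $x$ whose parent has label $0$. Solving \eqref{eq-0} for $\xi(x')$ shows that the corresponding vertices $x'$ contribute at most $C\sfa$ to $[\xi]$. Solving \eqref{eq-1} for $\xi(x)$ then gives $\sfa_1\le\sfa_2+o(1)\sfa$. So $\sfa_1\le(\frac12+o(1))\sfa$. This contradicts \eqref{eq-flow}, because $\theta>1/(2\theta)$.

Finally, let $W=0$ and let $J$ be bounded. By Proposition~\ref{prop-free}\,(iii) and \eqref{eq-Sigma},
$\sigma(H_\lb)\subset\sigma(H_0)+\lb\overline J\subset\Sigma_\lb$. As $\frac32\sqrt3<\frac83$, for small $\lb$ the spectrum lies in one fixed compact set $I$ of the admitted kind.
\end{proof}

\appendix

\section{Averages over the diagonal potential}\label{app}

Part (i) below is the spectral averaging bound of \cite{SW}. Part (ii) is the a priori bound of \cite{AM}. The other parts are variants of the decoupling inequalities in \cite{AM,A}. We write $\langle f\rangle_s=(\E_v|f|^s)^{1/s}$, where $\E_v$ averages over specified variables $v_j$ only.

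\begin{lemma}\label{lem-av}
Let $0<s<1$. No constant below depends on $\lb$, $B$, $b$ or $e$.
\begin{enumerate}[{\rm (i)}]
\item For a Borel set $Z$, the average of $\Tr\mu_x(Z)$ over $D(x)$ is at most $m\|\rho\|_\infty|Z|/\lb$. The same holds for the operators $H_w$.
\item Let $B$ be a finite square matrix with $\im B\ge0$. The $(j,k)$ entry of $G=(\lb\diag(v_i)-B)^{-1}$ satisfies $\langle G_{jk}\rangle_s\le C_s/\lb$, where the average is over $v_j$ and $v_k$.
\item Let the components of a vector $f$ be linear fractional in each of $k$ variables $v_j$, and let $0<s'<s$. Then $\langle f\rangle_s\le C(1-s)^{-k/s}\langle f\rangle_{s'}$. Here $C$ depends only on $s'$, $k$, $\rho$ and the number of components.
\item Let $\psi=(\lb V-B)^{-1}b$, with an $m\times m$ matrix $B$, $\im B\ge0$, and $b\in\CC^m$. Then $\E|V\psi|^s\le C_s\,\E|\psi|^s$.
\item Suppose in addition that $W$ is bounded, $\rho(v)\le C(1+|v|)^{-3}$ and $s\ge\frac12$. Let $\xi=\Pi\psi$ for an orthogonal projection $\Pi$, and let $e\in\RR$. With $\Lambda_s=C(1-s)^{-m}$,
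\[
\E|V\xi|^s\le\Lambda_s\,\E|\xi|^s,\qquad\lb^s\,\E|\xi|^s\le\Lambda_s\,\E|\Pi(\lb V-e)\xi|^s .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of {\rm (ii)--(v)}]
(ii) By (V) we may take the variables to be standard Cauchy, and by Fatou's lemma we may assume $\im B>0$. Let $g=\phi^*G\phi$ for a unit vector $\phi$ supported in $\{j,k\}$. For $v_j,v_k$ in the lower half-plane we have $\im g>0$. So $\re(-ig)^s$ is bounded, harmonic in each variable, and at least $\cos(\pi s/2)|g|^s$. Its Cauchy average is its value at $v_j=v_k=-i$, where $|g|\le1/\lb$. Polarization gives the claim.

(iii) Let $f=(\alpha v+\beta)/(\alpha'v+\beta')$ and $\kappa=|(\alpha,\beta)|/|(\alpha',\beta')|$. Substitute $v=\tan\theta$. Then $\theta$ has a bounded density, so the events $|f|>t\kappa$ and $|f|<\kappa/t$ have probability at most $C/t$. Hence
\begin{equation}\label{eq-mob}
c\,\kappa^s\le\E|f|^s\le C\kappa^s/(1-s).
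\end{equation}
This proves the scalar case with $k=1$. For more variables, iterate and use Minkowski's inequality to interchange the $L^s$ and $L^{s'}$ averages. Vectors are treated componentwise.

(iv) By Cramer's rule, $\psi_j$ is linear fractional in $v_j$ with constant numerator. So $\psi_j$ and $v_j\psi_j$ have the same $\kappa$, and \eqref{eq-mob} gives $\E|D\psi|^s\le C_s\E|\psi|^s$.

To treat $W$, write $\psi=\psi_W$ and average over $D$ only. We have
\[
\psi_W=\psi_0-(\lb V-B)^{-1}\lb W\psi_0,\qquad\psi_0=\psi_W+(\lb D-B)^{-1}\lb W\psi_W .
\]
Use $\langle fg\rangle_{s/2}\le\langle f\rangle_s\langle g\rangle_s$ together with (ii) and (iii). It follows that $\langle\psi_W\rangle_s$ and $\langle\psi_0\rangle_s$ agree up to a factor $C_s(1+\|W\|)$. Since $\E\|W\|^{2s}<\infty$, we obtain $\E|W\psi|^s\le C_s\langle\psi_0\rangle_s^s\le C_s'\,\E|\psi|^s$.

(v) The upper bound in \eqref{eq-mob} now also holds for the measure $(1+|v|)\rho(v)\,dv$. This gives the first inequality.

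Let $T$ be the compression of $\lb V-e$ to the range of $\Pi$. It is almost surely invertible, and $T^{-1}$ is the limit of $\Pi(\lb V-e-it(\one-\Pi))^{-1}\Pi$ as $t\to\infty$. By (ii) and Fatou's lemma, $\langle\|T^{-1}\|\rangle_{1/2}\le C/\lb$, where we average over $D$. Hence $\langle\xi\rangle_{1/4}\le C\lb^{-1}\langle T\xi\rangle_{1/2}\le C\lb^{-1}\langle T\xi\rangle_s$. Apply (iii) with $s'=\frac14$, take the power $s$, and average over $W$.
\end{proof}

\end{document}
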